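\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{fact}[lemma]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OOO}{O^*}
\newcommand{\one}{\mathbf{1}}
\newcommand{\BB}{\widetilde{B}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nnz}{nnz}

\title{Finding Triangles in Three-Dimensional Range Graphs\\
in Truly Subquadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study 3-cycles in graphs whose vertices are geometric objects and whose edges are defined by polynomial inequalities. Chan (SODA 2023) obtained subquadratic algorithms for such \emph{range graphs} in intrinsic dimension~2. His main open question was whether subquadratic time is possible in intrinsic dimension~3 and higher. We answer it positively for dimension~3, and prove the following:
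\begin{itemize}
\item For any $n$-vertex range graph of intrinsic dimension~3, we can find and count 3-cycles in $O(n^{2-\delta})$ expected time, for an absolute constant $\delta>0$. More generally, truly subquadratic time suffices whenever the three edge relations have intrinsic dimensions with $1/d_1+1/d_2+1/d_3\ge1$.
\item For $n$ disjoint lines, segments, or triangles in $\R^3$, we can find and count depth cycles of length~3 in truly subquadratic expected time. The case of lines was also asked by Chan.
\item For any range graph of intrinsic dimension $d\ge3$ and any $K\le n$, changing about $n^2/K^{1/d}$ entries of the adjacency matrix lowers its rank to about $K^{1-1/20000}$. Standard geometric partitions only give rank about $K$.
\end{itemize}
In dimension~3, the approach through biclique covers and range searching gives running time near $n^2$. The third result is what takes us below that bound. It combines polynomial partitioning with an algebraic identity that merges bicliques. The constant $\delta$ is very small, and intrinsic dimension~4 remains open.
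\end{abstract}

\section{Introduction}

Range searching tells us how to count the \emph{pairs} among $n$ geometric objects that satisfy a fixed semialgebraic condition. If the objects have $d$ degrees of freedom, near-$n^{2d/(d+1)}$ time suffices~\cite{AMS13,AAEKS22}, which is subquadratic for every~$d$. Much less is known about \emph{triples}, even when each condition involves only two members of the triple. The task is then to find a 3-cycle ($C_3$) in a graph that may have $\Theta(n^2)$ edges but is specified by $O(n)$ numbers. A typical instance comes from hidden surface removal: among $n$ rods in space, are there three such that the first passes over the second, the second over the third, and the third over the first?

Chan~\cite{Chan23} formalized these graphs as \emph{range graphs}. He measured their difficulty by the \emph{intrinsic dimension}, the largest number of coordinates of an object that appear in a single inequality. His algorithms for general range graphs are subquadratic up to intrinsic dimension~2. He singled out dimension 3 and higher as the main open question, and asked specifically about length-3 depth cycles among lines in~$\R^3$.

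\paragraph{Previous work.}
The following results are closest to ours.%
\footnote{The $\OOO$ notation hides a factor $n^\eps$ for an arbitrarily small constant $\eps>0$. Here $n$ is always the size of the original input, even when we discuss a smaller subproblem. ``Truly subquadratic'' means $O(n^{2-\delta})$ for a constant $\delta>0$.}
\begin{itemize}
\item Chan~\cite{Chan23} finds a $C_3$ in $\OOO(n^{7/4})$ time in intrinsic dimension~2. Building on Agarwal and Sharir~\cite{AS02}, he also obtains $\OOO(n^{9/5})$ time in the special case where each vertex is a \emph{single} point of $\R^3$ that serves for all of its inequalities. Intersection graphs of translates of one shape are an example.
\item Better bounds are known for particular planar objects. Kaplan et al.~\cite{KKMRSS19} find a $C_3$ in a disk graph in $O(n\log n)$ time. Chan and Yu~\cite{CY26} compute the girth of a segment intersection graph in $O(n^{1.483})$ expected time.
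\item Depth cycles were studied by Chazelle et al.~\cite{CEG92}, and the number of cuts needed to eliminate them is nearly settled~\cite{ArS18,AMiS20}. De Berg, Overmars, and Schwarzkopf~\cite{BOS94} decide in $\OOO(n^{4/3})$ time whether a set of rods has a depth cycle of \emph{some} length. That does not tell us whether it has one of length~3.
\end{itemize}
Without geometry, the running time is $\OOO(n^\omega)$, where $\omega\le9/4$ by a recent result of OpenAI (see~\cite{DLSW26}). It would not be subquadratic even if $\omega=2$. Abboud, Akmal, Safier, and Wallheimer~\cite{AASW26} have shown that bounded (distance) VC-dimension alone is of limited help for finding a $C_3$. Algebraic methods have lately overturned several other long-standing time bounds, including those for 3SUM and APSP~\cite{AV26} and for hypercliques~\cite{Fischer26,CIMY26,ALPPW26}. To our knowledge, the question about intrinsic dimension~3 has remained open.

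\paragraph{New results.}
Table~\ref{tbl} lists our algorithms. They all follow from Theorem~\ref{thm:main}, which counts 3-cycles in truly subquadratic time whenever the three edge relations have intrinsic dimensions satisfying
\[ \frac1{d_1}+\frac1{d_2}+\frac1{d_3}\ \ge\ 1. \]
The difficult cases are those with equality: $(3,3,3)$, $(2,4,4)$, and $(2,3,6)$. The first is Chan's question in dimension~3. The second gives the result on depth cycles.

\begin{table}[t]
\centering
\begin{tabular}{|l|l|ll|}\hline
input & pattern & run time & ref.\\\hline
range graph, intrinsic dimension 2 & $C_3$ & $\OOO(n^{7/4})$ & \cite{Chan23}\\
translates in 3D & $C_3$ or $I_3$ & $\OOO(n^{9/5})$ & \cite{Chan23}\\\hline
range graph, intrinsic dimension 3 & $C_3$ or $I_3$ & $O(n^{2-\delta})$ & Cor.~\ref{cor:3d}\\
range graph with $1/d_1+1/d_2+1/d_3\ge1$ & $C_3$ & $O(n^{2-\delta})$ & Thm.~\ref{thm:main}\\
unions of $O(1)$ disks or circles in 2D & $C_3$ or $I_3$ & $O(n^{2-\delta})$ & Cor.~\ref{cor:3d}\\
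unions of $O(1)$ translates in 3D & $C_3$ or $I_3$ & $O(n^{2-\delta})$ & Cor.~\ref{cor:3d}\\
lines, segments, or triangles in 3D & length-3 depth cycle & $O(n^{2-\delta})$ & Thm.~\ref{thm:depth}\\\hline
\end{tabular}
\caption{Earlier bounds (top) and new bounds (bottom). The new bounds are expected times and also hold for counting. The constant $\delta>0$ depends only on the intrinsic dimensions. $I_3$ denotes an independent set of size~3.}
\label{tbl}
\end{table}

The algorithms rest on a structural statement that may be useful elsewhere. In intrinsic dimension~$d$, geometric partitions cover all but $\OOO(n^2/K^{1/d})$ edges with $\OOO(K)$ disjoint bicliques. In the language of matrix rigidity~\cite{Valiant77}, changing that many entries of the adjacency matrix reduces its rank to $\OOO(K)$. We show that for $d\ge3$ the same number of changes reduces the rank to $\OOO(K^{1-1/20000})$ (Corollary~\ref{cor:rigid}). No algebraic or lattice structure is assumed of the input, whose coordinates are arbitrary reals.

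The improvement in running time is qualitative. Our $\delta$ is far too small to matter in practice, and we have not tried to optimize it.

\paragraph{Techniques.}
It helps to see first why dimension~3 is the critical case. Cover the edges between two of the parts by $K$ bicliques, leaving $m\approx n^2/K^{1/3}$ edges over. Chan's high-low algorithm spends at least $n$ time on each biclique. It handles the leftover edges by range searching in about $(mn)^{3/4}$ time. The two costs, $nK$ and $n^{9/4}/K^{1/4}$, are both equal to $n^2$ at $K=n$.

We lower the first cost by allowing cancellation. A biclique is a rank-one matrix $uv^T$, and two of them can be merged:
\begin{equation}\label{eq:swap}
 u_1v_1^T+u_2v_2^T\ =\ (u_1-u_2)(v_1-v_2)^T\ +\ u_1v_2^T+u_2v_1^T.
\end{equation}
Suppose the matrix is divided into a $q\times q$ grid of blocks, with the first biclique inside block $(i,j)$ and the second inside block $(j,i)$. Then both cross terms fall into \emph{diagonal} blocks. If every block holds one biclique, we can thus roughly halve the rank by changing a $1/q$ fraction of the entries.

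Bicliques from range searching do not normally fit into a common grid, because the second side is partitioned afresh in every subproblem. In Section~\ref{sec:covers}, we obtain \emph{aligned biclique covers}. Multiplying each local partitioning polynomial by a global one makes all the local partitions refine a few fixed ones, at negligible cost.

In Section~\ref{sec:swaps}, we strengthen (\ref{eq:swap}) so that it saves a polynomial factor, and apply it to aligned covers. Identity (\ref{eq:swap}) is the \emph{swap identity} that Fischer~\cite{Fischer26} used for hypercliques. He notes that it is a form of the Cauchy--Binet formula and also appears in~\cite{Claude26}. To amplify it we interpolate on a typical range of weights, as Alman and Williams~\cite{AW17} did to show that Walsh--Hadamard matrices are not rigid. Chan, Itakura, Ma, and Yu~\cite{CIMY26} use a related digit-by-digit identity. We claim no novelty for these algebraic ingredients. What is new is that they can be made to work on arbitrary semialgebraic inputs.

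Merged bicliques have large supports, so range searching with them is too slow. Section~\ref{sec:highlow} deals with this by a signed version of Chan's \emph{high-low trick}. We make the bicliques lopsided, so that range searching stays affordable on one side. On the other side we process all merged bicliques together by rectangular matrix multiplication.

Section~\ref{sec:depth} gives the application to depth cycles.

\section{Preliminaries}

We work in the real RAM model, with random bits and arithmetic on $O(\log n)$-bit integers. All algorithms are Las Vegas, and all time bounds are expected. The following definition restates Chan's notion of a range graph for one pair of parts.

\begin{definition}
A matrix $M\in\{0,1\}^{X\times Y}$ is a \emph{range matrix of intrinsic dimension $d$} if we are given the following description of $M$, and also one of $M^T$. Each row $x$ has a point $p(x)$ in a space of constant dimension. Each column $y$ has a range $R(y)$ in that space, and $M[x,y]=1$ iff $p(x)\in R(y)$. Each range is a Boolean combination of $O(1)$ polynomial inequalities of constant degree, and each inequality involves at most $d$ coordinates.

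For a constant $0<a<1$, we say that $M$ has \emph{exponent $a$} if $d\le1/a$.
\end{definition}

Submatrices, transposes, and complements of range matrices are range matrices of the same intrinsic dimension.

A \emph{tripartite range graph} has parts $X,Y,Z$ of size at most $n$. Its edges are given by range matrices $A$ on $X\times Y$, $B$ on $Y\times Z$, and $C$ on $Z\times X$. The number of 3-cycles is $\tr(ABC)$. For an uncolored graph we take three copies of the vertex set and divide the count by~6. Loops can be excluded by making the index of a vertex one of its coordinates.

We compute $\tr(ABC)$ in the field $\F$ of integers modulo a prime between $n^3+1$ and $2n^3$, which determines it. We write $\nnz(S)$ for the number of nonzero entries of $S$, and $\one_I$ for the indicator vector of a set~$I$. Sparse matrices are stored as lists of nonzero entries.

The only fast matrix multiplication result we need is a classical one.

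\begin{fact}[Lotti and Romani~\cite{LR83}]\label{fact:mm}
For every $\eta>0$ there is an integer $k\ge1$ such that an $N\times N$ matrix and an $N\times N^k$ matrix can be multiplied with $O(N^{k+1+\eta})$ arithmetic operations.
\end{fact}

The algorithm applies a fixed bilinear scheme over $\mathbb Q$ recursively, so it is valid in $\F$ once $n$ is large enough.

\section{Technique 1: Aligned Biclique Covers}\label{sec:covers}

We will stop the usual recursive construction of a biclique cover before it is finished.

\begin{definition}
A \emph{partial cover} of $M\in\{0,1\}^{X\times Y}$ is a family of pairwise disjoint rectangles $X_e\times Y_e$ that together contain all ones of $M$. Each rectangle is declared either \emph{full}, in which case all its entries are~1, or \emph{open}.
\end{definition}

Thus $M$ is the sum of the matrices $\one_{X_e}\one_{Y_e}^T$ over the full rectangles, plus the restriction of $M$ to the open rectangles.

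Properties (i)--(iii) of the next lemma are what one expects from multi-level partition trees. The last paragraph of the lemma is the extra property that Section~\ref{sec:swaps} needs. The proof is in Appendix~\ref{app:step}--\ref{app:cover}.

\begin{lemma}\label{lem:cover}
Let $M$ be an $X\times Y$ range matrix of exponent $a$, with $|X|\le s$ and $|Y|\le t$, and let $1\le P\le s$. In $\OOO(s+tP^{1-a})$ time we can compute a partial cover whose rectangles are divided into $\OOO(1)$ \emph{classes}. Each class has a \emph{scale} $P'\in[1,P]$. Either all its rectangles are full, or all are open and $P'=P$. In a class of scale $P'$:
\begin{enumerate}
\item[(i)] there are $\OOO(P')$ rectangles, and their row sets are pairwise disjoint;
\item[(ii)] $|X_e|=\OOO(s/P')$ and $|Y_e|=\OOO(t/(P')^a)$;
\item[(iii)] each column lies in $\OOO((P')^{1-a})$ rectangles.
\end{enumerate}
Suppose further that the lemma is applied, with the same $P$, to any number of submatrices of one range matrix with row set $X_0$, where $\max\{P,|X_0|\}\le s_0$. After $\OOO(s_0)$ preprocessing time, the covers can be \emph{aligned with respect to $X_0$}, in the following sense. The classes of each cover carry distinct \emph{names} from a common set of $\OOO(1)$ names. A name determines the scale $P'$ and a partition of $X_0$ into parts of size $\OOO(s_0/P')$. Every row set in a class of that name lies inside one of these parts.
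\end{lemma}

Applying the lemma once on each side lets us control the shape of the rectangles.

\begin{corollary}\label{cor:two}
Let $M$, $s$, $t$ be as above, and let $P,Q\ge1$ satisfy $PQ^a\le s$ and $QP^a\le t$. In $\OOO(sQ^{1-a}+tP^{1-a})$ time we can compute a partial cover with $\OOO(PQ)$ rectangles such that:
\begin{enumerate}
\item[(i)] each row lies in $\OOO(Q^{1-a})$ rectangles, and each column in $\OOO(P^{1-a})$;
\item[(ii)] each open rectangle has $|X_e|=\OOO(s/(PQ^a))$ and $|Y_e|=\OOO(t/(QP^a))$;
\item[(iii)] the rectangles are of two kinds. Those of the first kind are full, and each row lies in $\OOO(1)$ of them. Those of the second kind form $\OOO(P)$ groups, each consisting of $\OOO(Q)$ rectangles within a common set of $\OOO(s/P)$ rows.
\end{enumerate}
In particular, the open rectangles contain $\OOO(t/(PQ)^a)$ entries of each row and $\OOO(s/(PQ)^a)$ entries of each column.
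\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:cover} with parameter $P$. Its full rectangles form the first kind. There are $\OOO(P)$ open rectangles, each with $\OOO(s/P)$ rows and $\OOO(t/P^a)$ columns. Apply the lemma to the transpose of each, with parameter $Q\le t/P^a$, to obtain one group.

In the first round, a row lies in $\OOO(1)$ rectangles and a column in $\OOO(P^{1-a})$. Within a group, a row lies in $\OOO(Q^{1-a})$ rectangles and a column in $\OOO(1)$. This gives (i), and the size bounds of the lemma give (ii) and (iii). The second round takes $\OOO(P(t/P^a+(s/P)Q^{1-a}))$ time. The last claim follows by multiplying the bounds in (i) and (ii).
\end{proof}

We also recover the known bound for offline range counting (see, e.g.,~\cite{AAEKS22}), in a form that is convenient to sum.

\begin{corollary}\label{cor:matvec}
An $s\times t$ range matrix of exponent $a$ can be multiplied by a vector, on either side, in $\OOO(s+t+\lambda+st/\lambda^a)$ time for every $\lambda\ge1$.
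\end{corollary}
\begin{proof}
Given a partial cover, the product takes time proportional to the total side length of the full rectangles plus the total area of the open ones. If $s\ge t^{1/a}$, use Corollary~\ref{cor:two} with $P=t^{1/a}$ and $Q=1$, for a total of $\OOO(s)$. The case $t\ge s^{1/a}$ is symmetric. Otherwise the equations $PQ^a=s$ and $QP^a=t$ have a solution with $P,Q\ge1$, and the total is $\OOO(PQ)=\OOO((st)^{1/(1+a)})$. Finally, $(st)^{1/(1+a)}$ is at most $\lambda$ if $st\le\lambda^{1+a}$, and at most $st/\lambda^a$ otherwise.
\end{proof}

\section{Technique 2: Swaps}\label{sec:swaps}

\subsection{A low-rank substitute for the identity matrix}

If the vectors $u_e$ and $v_e$ are the columns of $U$ and $V$, then $\sum_eu_ev_e^T=UIV^T$. Identity (\ref{eq:swap}) replaces $I$ by a matrix of about half the rank and confines the error to the diagonal blocks. By allowing errors \emph{near} the diagonal in Hamming distance, we can save a polynomial factor.

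\begin{lemma}\label{lem:swap}
Let $q=2^m\le n$. There is a matrix $G$ over $\F$, with rows and columns indexed by pairs $(\alpha,\beta)\in\{0,1\}^m\times\{0,1\}^m$, such that
\begin{enumerate}
\item[(i)] $G$ has rank at most $2q^{2-1/4000}$;
\item[(ii)] $(I-G)[(\alpha,\beta),(\alpha',\beta')]=0$ unless $\alpha$ and $\beta'$ differ in at most $m/50$ positions.
\end{enumerate}
A rank factorization of $G$ can be computed in $\OOO(q^6)$ time.
\end{lemma}
\begin{proof}
Let $T_i$ be the permutation matrix that exchanges the bits $\alpha_i$ and $\beta_i$. Put
\[ T=T_1\cdots T_m\qquad\text{and}\qquad N=\sum_{i=1}^m (I-T_i)/2. \]
The space $\F^{q^2}$ is a tensor product of $m$ copies of $\F^4$. The matrix $T_i$ acts on the $i$-th copy only, where it has eigenvalue $1$ with multiplicity 3 and eigenvalue $-1$ with multiplicity~1. Hence $\F^{q^2}$ is a direct sum of subspaces $E_0,\ldots,E_m$, where $E_j$ has dimension $\binom mj3^{m-j}$, and $N=j$ and $T=(-1)^j$ on $E_j$.

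Call $j\in\{0,\ldots,m\}$ \emph{typical} if $|j-m/4|\le m/100$. There are at most $m/50+1$ typical values, and they are distinct in $\F$. So there is a polynomial $\phi$ of degree at most $m/50$ with $\phi(j)=(-1)^j$ for all typical~$j$. Define
\[ G\ =\ I-T\,\phi(N). \]
Then $G$ vanishes on $E_j$ for every typical $j$. The ratio $\dim E_j/q^2$ is the probability that a binomial variable with parameters $m$ and $1/4$ equals $j$. By Hoeffding's inequality, the rank of $G$ is at most $2q^2e^{-m/5000}\le2q^{2-1/4000}$.

The $T_i$ are commuting involutions, so $\phi(N)$ is a linear combination of products $\prod_{i\in J}T_i$ with $|J|\le m/50$. Therefore $I-G=T\phi(N)$ is a linear combination of the products $\prod_{i\notin J}T_i$. Such a product is nonzero at $((\alpha,\beta),(\alpha',\beta'))$ only if $\beta'_i=\alpha_i$ for all $i\notin J$. This proves (ii).

We compute $G$ from its definition and factor it by Gaussian elimination.
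\end{proof}

\subsection{Rigidity of range matrices}

Corollary~\ref{cor:two} with $P=Q=r$ gives $\OOO(r^2)$ bicliques and leaves $\OOO(st/r^{2a})$ entries over. The next theorem leaves the same number of entries with polynomially smaller rank.

\begin{theorem}\label{thm:rigid}
Let $M$ be an $X\times Y$ range matrix of exponent $a\le1/3$, with $|X|\le s$ and $|Y|\le t$. Let $r\ge1$ satisfy $r^2\le\min\{s,t,n\}$. In $\OOO(str^2)$ time we can write $M=L+S$ over $\F$, where $L$ is an explicit sum of $\OOO(r^{2-1/10000})$ matrices of the form $uv^T$, and $\nnz(S)=\OOO(st/r^{2a})$.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:cover} to $M$ with $P=r$, and put the $\OOO(r)$ full rectangles into $L$. Then apply the lemma to the transpose of each open rectangle, again with $P=r$, aligning these covers with respect to~$Y$. This is allowed since $r\le t/r^a$. The second-round classes of scale $r'$ contain $\OOO(rr')$ rectangles altogether, with
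\[ |X_e|=\OOO\!\left(\frac{s}{r(r')^a}\right)\qquad\text{and}\qquad |Y_e|=\OOO\!\left(\frac{t}{r^ar'}\right). \]
Only $\OOO(1)$ scales occur. Three kinds of second-round rectangles need no further work:
\begin{itemize}
\item Open rectangles go into $S$. They have $r'=r$, so their total area is $\OOO(st/r^{2a})$.
\item Full rectangles with $|Y_e|\le t/r^{1+a}$ go into $S$. At scale $r'$ their total area is $\OOO(st\,(r')^{1-a}/r^{1+a})$, which is $\OOO(st/r^{2a})$.
\item The other full rectangles of scale at most $r^{14/15}$ go into $L$. There are $\OOO(r^{29/15})$ of them.
\end{itemize}
Divide the remaining rectangles into $\OOO(1)$ families, according to the class of their first-round parent and the name of their own class. It suffices to handle one family~$E$.

\medskip\noindent\emph{The grid.}
The row sets of the parents are pairwise disjoint; call them \emph{row parts}. The name determines a partition of $Y$ into \emph{column parts} of size $\OOO(t/r^{14/15})$. Each $e\in E$ lies inside one row part and one column part, and has $|Y_e|>t/r^{1+a}$. The rectangles are spread out over this grid, in the following sense.
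\begin{itemize}
\item There are $\OOO(r^2)$ rectangles in all, and $\OOO(r)$ in any one row part.
\item The rectangles of $E$ in one row part belong to one class of one cover, so their column sets are disjoint. Hence a given row part and a given column part share
\[ \OOO\!\left(\frac{t/r^{14/15}}{t/r^{1+a}}\right)=\OOO(r^{a+1/15})\le\OOO(r^{2/5}) \]
rectangles.
\item Each column lies in $\OOO(r^{1-a})$ parents, and therefore in $\OOO(r^{1-a})$ rectangles of $E$. Hence a column part contains $\OOO(r^{1-a}\cdot r^{a+1/15})=\OOO(r^{16/15})$ rectangles.
\end{itemize}

\noindent\emph{Random labels.}
Choose $q=2^m$ with $r^{4/5}/2<q\le r^{4/5}$. Give each row part and each column part an independent uniform label in $\{0,1\}^m$. The label of a rectangle is the pair $(\alpha,\beta)$ formed by the labels of its row part and its column part. Two rectangles get the same label with probability $1$, $1/q$, or $1/q^2$, according to whether they share both parts, exactly one, or neither. So the expected number of rectangles with the same label as a fixed $e\in E$ is
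\[ \OOO\big(r^{2/5}+(r+r^{16/15})/q+r^2/q^2\big)\ =\ \OOO(r^{2/5}). \]
Call $e$ \emph{crowded} if this number exceeds $\Lambda=\lceil r^{2/5+1/10000}\rceil$. By Markov's inequality, the expected number of crowded rectangles is $\OOO(r^{2-1/10000})$. Put them into $L$. Split the other rectangles into $\Lambda$ \emph{layers}, each containing at most one rectangle of each label.

\medskip\noindent\emph{Merging a layer.}
Fix a layer. Let $U$ and $V$ be the matrices whose columns of index $(\alpha,\beta)$ are $\one_{X_e}$ and $\one_{Y_e}$, where $e$ is the rectangle of the layer with this label. If there is no such rectangle, both columns are zero. With $G$ from Lemma~\ref{lem:swap}, the sum of the layer is
\[ UV^T\ =\ UGV^T+U(I-G)V^T. \]
Put the first term into $L$ and the second into $S$. Over all layers, the rank added to $L$ is
\[ O\big(\Lambda q^{2-1/4000}\big)\ =\ O\big(r^{2/5+1/10000+8/5-1/5000}\big)\ =\ O\big(r^{2-1/10000}\big). \]

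Now consider an entry $(x,y)$ of the second term. If $U[x,(\alpha,\beta)]\ne0$, then $\alpha$ is the label of the row part of $x$. If $V[y,(\alpha',\beta')]\ne0$, then $\beta'$ is the label of the column part of $y$. By Lemma~\ref{lem:swap}(ii), the entry is therefore zero in every layer unless these two labels differ in at most $m/50$ positions. The binary entropy of $1/50$ is less than $1/6$, so this event has probability at most $q^{-5/6}=O(r^{-2/3})$. Since $a\le1/3$, the expected number of nonzero entries added to $S$ is $O(st/r^{2a})$.

\medskip\noindent\emph{Running time.}
Factoring $G$ takes $\OOO(q^6)$ time. Forming the vectors of $L$ takes $\OOO(r^2q^2(s+t))$ time. We then compute $S=M-L$ entry by entry in $\OOO(str^2)$ time. As $s,t\ge r^2$, this dominates the other steps, including the two rounds of covering. With probability at least $1/3$, the number of terms of $L$ and $\nnz(S)$ are both within three times the bounds on their expectations. We repeat the labeling until they are.
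\end{proof}

Apart from the running time, the proof is equally valid over $\mathbb Q$. Taking $s=t=n$ and $r=\sqrt K$ gives the statement from the introduction.

\begin{corollary}\label{cor:rigid}
Let $d\ge3$ and $1\le K\le n$. Every $n\times n$ range matrix of intrinsic dimension $d$ can be brought to rank $\OOO(K^{1-1/20000})$ by changing $\OOO(n^2/K^{1/d})$ entries.
\end{corollary}

\section{Technique 3: Signed High-Low Tricks}\label{sec:highlow}

Throughout this section, $A$, $B$, $C$ are the matrices of a tripartite range graph. They have exponents $a$, $b$, $c$ respectively, where
\[ a+b+c=1. \]
Chan's algorithm distinguishes high edges, which lie in large bicliques, from low edges. For us the high part of a matrix will be a low-rank matrix, and the low part a sparse matrix with arbitrary entries in~$\F$.

\subsection{Traces with sparse factors}

We first treat the case of two sparse factors, and then use it for the case of one.

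\begin{lemma}\label{lem:twosparse}
Let $S$ be an $X\times Y$ matrix with at most $m$ nonzero entries. Let $S'$ be a $Y\times Z$ matrix with at most $\Delta\ge1$ nonzero entries per row. If $m\Delta=\OOO(n^{2+c-\xi})$ with $0<\xi\le1$, then $\tr(SS'C)$ can be computed in $\OOO(m+n\Delta+n^{2-\xi/2})$ time.
\end{lemma}
\begin{proof}
The trace is $\sum_y S'[y,\cdot]\;C\;S[\cdot,y]$. If column $y$ of $S$ has $m_y$ nonzero entries, the term for $y$ involves a submatrix of $C$ with at most $\Delta$ rows and $m_y$ columns. Evaluate it by Corollary~\ref{cor:matvec} with $\lambda=n^{1-\xi/2}$. The total time is $\OOO(m+n\Delta+n\lambda+m\Delta/\lambda^c)$, and $m\Delta/\lambda^c=\OOO(n^{2-\xi+c\xi/2})$.
\end{proof}

\begin{lemma}\label{lem:onesparse}
Let $S$ be an $X\times Y$ matrix with $\nnz(S)=\OOO(n^{2-a-\xi})$, where $0<\xi\le\min\{a,b,c\}$. Then $\tr(SBC)$ can be computed in $\OOO(n^{2-\xi/4})$ time.
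\end{lemma}
\begin{proof}
Apply Corollary~\ref{cor:two} to $B$, with $s=t=n$ and with $P,Q\ge1$ defined by
\[ P^{1-b}=n^{c-\xi/2}\qquad\text{and}\qquad Q^{1-b}=n^{a+b\xi/2}. \]
Then $PQ=n^{1-\xi/2}\le n$, so the hypotheses of the corollary hold. The cover is computed in $\OOO(n^{2-\xi})$ time. We consider the two kinds of rectangles separately.
\begin{itemize}
\item {\sc Full rectangles.} A full rectangle $Y_e\times Z_e$ contributes $(\one_{Z_e}^TC)(S\one_{Y_e})$.

Each $y$ lies in $\OOO(Q^{1-b})$ rectangles. So all the vectors $S\one_{Y_e}$ can be computed directly in time
\[ \OOO(nPQ+\nnz(S)\,Q^{1-b})\ =\ \OOO(n^{2-\xi/2}). \]
By Corollary~\ref{cor:matvec} with $\lambda=n$, the vector $\one_{Z_e}^TC$ takes $\OOO(n+|Z_e|n^{1-c})$ time. Since $\sum_e|Z_e|=\OOO(nP^{1-b})=\OOO(n^{1+c-\xi/2})$, the total is again $\OOO(n^{2-\xi/2})$.
\item {\sc Open rectangles.} Let $S'$ be the restriction of $B$ to the open rectangles. They contain $\Delta=\OOO(n^{1-b+b\xi/2})$ entries of each row, so $S'$ can be listed in time $\OOO(n\Delta)\le\OOO(n^{2-\xi/2})$. Also $\nnz(S)\,\Delta=\OOO(n^{2+c-\xi/2})$. Lemma~\ref{lem:twosparse} computes $\tr(SS'C)$ in $\OOO(n^{2-\xi/4})$ time.\qedhere
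\end{itemize}
\end{proof}

Both lemmas remain valid after a cyclic shift of $(A,B,C)$ and $(a,b,c)$.

\subsection{Traces with a low-rank factor}

From now on assume that $a\le1/3$. Let $k$ be the integer that Fact~\ref{fact:mm} gives for $\eta=(1-b)/240000$, and set
\[ \sigma=\frac{\min\{a,b,c\}}{10k},\qquad \gamma=\frac{\sigma}{20000},\qquad \rho=n^{1-\gamma}. \]
We will use Theorem~\ref{thm:rigid} only on the open rectangles of a cover, and only with the small parameter $r=n^\sigma$. This keeps the merged vectors fairly sparse.

\begin{lemma}\label{lem:factor}
In $\OOO(n^{2-a/2})$ time we can write $A=UV^T+S_A$, where $U$ and $V$ have $\OOO(\rho)$ columns and
\[ \nnz(U)=\OOO(\rho\, n^c),\qquad \nnz(V)=\OOO(\rho\, n^{b+3\sigma}),\qquad \nnz(S_A)=\OOO(n^{2-a-a\gamma}). \]
\end{lemma}
\begin{proof}
Let $\mu=2\sigma-\gamma$. Apply Corollary~\ref{cor:two} to $A$, with $P,Q\ge1$ defined by
\[ P^{1-a}=n^{b+a\mu}\qquad\text{and}\qquad Q^{1-a}=n^{c-\mu}. \]
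This takes $\OOO(n^{2-a})$ time. We have $K:=PQ=n^{1-\mu}\le\rho$. Put
\[ s:=\frac n{PQ^a}=n^c\qquad\text{and}\qquad t:=\frac n{QP^a}=n^{b+(1+a)\mu}\le n^{b+3\sigma}. \]

Each of the $\OOO(K)$ full rectangles gives one column of $U$ and one of $V$. By Corollary~\ref{cor:two}(i), these columns have $\OOO(nQ^{1-a})=\OOO(Ks)$ nonzero entries in $U$ and $\OOO(nP^{1-a})=\OOO(Kt)$ in $V$.

Each of the $\OOO(K)$ open rectangles has $\OOO(s)$ rows and $\OOO(t)$ columns. Apply Theorem~\ref{thm:rigid} to it with $r=n^\sigma$, noting that $r^2\le\min\{s,t\}$. The total number of new columns is
\[ \OOO(Kr^{2-1/10000})\ =\ \OOO(n^{1-\mu+2\sigma-2\gamma})\ =\ \OOO(\rho). \]
Each has $\OOO(s)$ nonzero entries in $U$ and $\OOO(t)$ in $V$. Since $Kst=n^2/K^a$ and $Kr^2=n^{1+\gamma}$, the sparse parts have
\[ \OOO(Kst/r^{2a})\ =\ \OOO(n^2/(Kr^2)^a)\ =\ \OOO(n^{2-a-a\gamma}) \]
nonzero entries in total. The time is $\OOO(Kstr^2)\le\OOO(n^{2-a+3\sigma})\le\OOO(n^{2-a/2})$.
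\end{proof}

The columns of $U$ are sparse enough to be multiplied by $C$ in near-linear time each, on average. The columns of $V$ are too dense for this, by a factor $n^{3\sigma}$. We therefore multiply $V$ only by the high part of $B$, and treat all its columns together.

\begin{lemma}\label{lem:lowrank}
Let $U$ and $V$ be as in Lemma~\ref{lem:factor}. In $\OOO(n^{2-\gamma/3})$ time we can list a $Y\times Z$ matrix $S_B$ with $\OOO(n^{1-b-b\gamma/3})$ nonzero entries per row, and compute $\tr(UV^T\BB C)$ for $\BB=B-S_B$.
\end{lemma}
\begin{proof}
It suffices to compute the dense matrices $CU$ and $\BB^TV$. Both have at most $n$ rows and $\OOO(\rho)$ columns, and the trace is the sum of the products of their corresponding entries.

We compute $CU$ one column at a time, by Corollary~\ref{cor:matvec} with $\lambda=n$. The time is $\OOO(n\rho+\nnz(U)\,n^{1-c})=\OOO(n^{2-\gamma})$.

For the other matrix, let $\zeta=3\sigma/(1-b)$. Apply Corollary~\ref{cor:two} to $B^T$, whose rows are indexed by $Z$, with
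\[ P=n^{1-\zeta}\qquad\text{and}\qquad Q=n^{\zeta+\gamma/3}. \]
The hypotheses hold, because $PQ^b=n^{1-3\sigma+b\gamma/3}\le n$ and $QP^b=n^{b+3\sigma+\gamma/3}\le n$. We also note that
\begin{equation}\label{eq:zeta}
 \zeta+\gamma/3\ \le\ 4\sigma/(1-b)\ \le\ 1/(5k).
\end{equation}
The cover takes $\OOO(n^{6/5}+n^{2-b})$ time. Let $S_B$ be the restriction of $B$ to the open rectangles. Since $PQ=n^{1+\gamma/3}$, these contain $\OOO(n^{1-b-b\gamma/3})$ entries for each $y\in Y$, and $S_B$ can be listed in $\OOO(n^{2-b})$ time.

Now $\BB^T=\sum_e\one_{Z_e}\one_{Y_e}^T$, where the sum is over the full rectangles. We multiply it by $V$ in two steps.
\begin{itemize}
\item {\sc Step 1.} For each full rectangle, compute the row vector $w_e=\one_{Y_e}^TV$. Each $y$ lies in $\OOO(P^{1-b})=\OOO(n^{1-b-3\sigma})$ rectangles, so the total time is
\[ \OOO\big(\rho PQ+\nnz(V)\,n^{1-b-3\sigma}\big)\ =\ \OOO\big(n^{2-2\gamma/3}+n^{2-\gamma}\big). \]
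\item {\sc Step 2.} For each $z$, add up the vectors $w_e$ with $z\in Z_e$. We use Corollary~\ref{cor:two}(iii). The rectangles of the first kind take $\OOO(n\rho)$ time in total.

A group of the second kind has $\OOO(Q)$ rectangles and involves $\OOO(n^\zeta)\le\OOO(Q)$ elements of $Z$. Its contribution is the product of an $\OOO(Q)\times\OOO(Q)$ incidence matrix with the $\OOO(Q)\times\OOO(\rho)$ matrix whose rows are the vectors $w_e$. By (\ref{eq:zeta}), $Q^k\le\rho$. Cutting the product into blocks and using Fact~\ref{fact:mm}, we compute it in $\OOO(\rho Q^{1+\eta})$ time.

By (\ref{eq:zeta}) and the choice of $\eta$, we have $Q^\eta\le n^{\sigma/60000}=n^{\gamma/3}$. So all $\OOO(P)$ groups together take time
\[ \OOO(\rho\cdot PQ\cdot Q^\eta)\ =\ \OOO(n^{1-\gamma}\cdot n^{1+\gamma/3}\cdot n^{\gamma/3})\ =\ \OOO(n^{2-\gamma/3}).\qedhere \]
\end{itemize}
\end{proof}

\subsection{$C_3$ in 3D range graphs}

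\begin{theorem}\label{thm:main}
Let $d_1,d_2,d_3$ be positive integers with $1/d_1+1/d_2+1/d_3\ge1$. There is a constant $\delta>0$, depending only on $d_1,d_2,d_3$, for which the following holds. Given a tripartite range graph with $n$ vertices whose three matrices have intrinsic dimensions $d_1,d_2,d_3$, we can count its 3-cycles, and report one if there is any, in $O(n^{2-\delta})$ expected time.
\end{theorem}
\begin{proof}
By a cyclic shift, assume that $d_1$ is the largest of the three. If $d_1<3$, raise it to 3, which preserves the hypothesis. Divide $(1/d_1,1/d_2,1/d_3)$ by the sum of its entries to obtain $(a,b,c)$. Then $A,B,C$ have exponents $a,b,c$, with $a+b+c=1$ and $a\le1/3$.

Write $A=UV^T+S_A$ by Lemma~\ref{lem:factor}, and $B=\BB+S_B$ by Lemma~\ref{lem:lowrank}. Then
\[ AB\ =\ S_AB+UV^T\BB+(A-S_A)S_B. \]
Multiplying by $C$ and taking traces gives
\[ \tr(ABC)\ =\ \tr(S_ABC)+\tr(UV^T\BB C)+\tr(S_BCA)-\tr(S_AS_BC). \]
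We compute the four terms as follows.
\begin{itemize}
\item The first takes $\OOO(n^{2-a\gamma/4})$ time, by Lemma~\ref{lem:onesparse} with $\xi=a\gamma$.
\item The second takes $\OOO(n^{2-\gamma/3})$ time, by Lemma~\ref{lem:lowrank}.
\item The third takes $\OOO(n^{2-b\gamma/12})$ time, by the cyclic shift of Lemma~\ref{lem:onesparse} with $\xi=b\gamma/3$.
\item The fourth takes $\OOO(n^{2-a\gamma/2})$ time, by Lemma~\ref{lem:twosparse} with $\Delta=\OOO(n^{1-b})$ and $\xi=a\gamma$.
\end{itemize}
So we may take $\delta=\min\{a,b\}\,\gamma/13$.

To report a 3-cycle, split each part in half, count the 3-cycles in the eight resulting subgraphs, and recurse in one that has a positive count. The costs form a decreasing geometric series.
\end{proof}

Chan's $\OOO(n^{9/5})$ algorithm requires each object to be a single point of $\R^3$. Theorem~\ref{thm:main} has no such restriction, so it applies to objects that consist of several independently placed pieces.

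\begin{corollary}\label{cor:3d}
There is an absolute constant $\delta>0$ such that, in any $n$-vertex range graph of intrinsic dimension~3, we can count and find copies of $C_3$ or $I_3$ in $O(n^{2-\delta})$ expected time. This includes the intersection graphs of $n$ objects of either of the following types:
\begin{itemize}
\item unions of $O(1)$ disks or circles of arbitrary radii in $\R^2$;
\item unions of $O(1)$ translates of fixed semialgebraic shapes in $\R^3$.
\end{itemize}
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} to the graph or to its complement. In both examples a piece has three parameters, and two objects meet iff some two of their pieces do.
\end{proof}

\section{Depth Cycles in 3D}\label{sec:depth}

Consider pairwise disjoint convex objects in $\R^3$ that are \emph{nonvertical}, meaning that each meets every vertical line at most once. Write $s\succ t$ if some vertical line meets $s$ above $t$. A \emph{length-3 depth cycle} is a triple with $s\succ t\succ u\succ s$.

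For full lines with pairwise nonparallel projections, the relation $\succ$ is a tournament. The number of 3-cycles in a tournament is determined by its out-degrees, and Corollary~\ref{cor:matvec} computes these in $\OOO(n^{8/5})$ time. So in general position, the question about lines in~\cite{Chan23} has an easy answer. For segments and triangles, most pairs may be incomparable and this argument fails.

The relation $\succ$ has intrinsic dimension~4, which is too large for a direct use of Theorem~\ref{thm:main}. We keep just enough of the tournament argument to reach the case $(4,2,4)$.

\begin{theorem}\label{thm:depth}
Given $n$ pairwise disjoint nonvertical lines in $\R^3$, or $n$ pairwise disjoint nonvertical segments and triangles, we can count the length-3 depth cycles, and report one if there is any, in $O(n^{2-\delta})$ expected time for an absolute constant $\delta>0$.
\end{theorem}
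\begin{proof}
Let $\bar s$ denote the $xy$-projection of $s$. For $s\ne t$, the difference of heights is continuous and nonzero on the convex set $\bar s\cap\bar t$. So exactly one of $s\succ t$ and $t\succ s$ holds if $\bar s$ meets $\bar t$, and neither holds otherwise.

Let $H$ be the 0-1 matrix of $\succ$. Then $W=H+H^T$ is the adjacency matrix of the intersection graph of the projections. A triple with pairwise intersecting projections is either a depth cycle or has a unique object above the other two. The trace $\tr(W^3)$ counts each such triple six times, and $\tr(HWH^T)$ counts each triple of the second type twice. So the number of depth cycles is
\[ \tfrac16\tr(W^3)-\tfrac12\tr(HWH^T). \]
By Theorem~\ref{thm:main}, it suffices to show that $W$ has intrinsic dimension at most 2 and $H$ at most~4.

After a shear of the $xy$-plane, every edge lies on a line of the form $y=\lambda_1x+\lambda_2$, $z=\lambda_3x+\lambda_4$. Represent an object by the coordinates of its vertices, the four parameters of each edge, the three parameters of a nonvertical plane containing it, its type, and its index.

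Whether two projections meet is decided by comparing coordinates and by testing projected vertices against projected lines. Each test involves at most two coordinates of either object. This settles $W$.

For segments and triangles, a nonempty set $\bar s\cap\bar t$ has an extreme point. That point is either the projection of a vertex or the crossing of two nonparallel projected edges. Hence $s\succ t$ iff one of the following holds:
\begin{itemize}
\item a vertex of $s$ projects into $\bar t$ and lies above the plane of $t$;
\item a vertex of $t$ projects into $\bar s$ and lies below the plane of $s$;
\item an edge of $s$ and an edge of $t$, with parameters $\lambda$ and $\lambda'$, have intersecting projections, and
\[ (\lambda_1-\lambda_1')\big[(\lambda_1-\lambda_1')(\lambda_4-\lambda_4')-(\lambda_2-\lambda_2')(\lambda_3-\lambda_3')\big]\ >\ 0. \]
\end{itemize}
Each inequality involves at most four coordinates of either object. For full lines, we use the displayed inequality when $\lambda_1\ne\lambda_1'$, and compare $\lambda_4$ with $\lambda_4'$ when the projections coincide. This settles $H$.

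To report a cycle, split the objects into four nearly equal groups, and recurse on a union of three groups that has a positive count.
\end{proof}

\section{Final Remarks}

We have settled Chan's main question in dimension~3, but not in higher dimensions. Several issues remain.
\begin{itemize}
\item \emph{The size of $\delta$.} Using the recent bound $\omega(1,1,k)\le k+1+1/(4k)$ of Uzna\'nski (as stated in~\cite{CIMY26}) in Fact~\ref{fact:mm}, our parameters give $\delta=10^{-13}$ in Corollary~\ref{cor:3d}. Much of this loss comes from choices made to keep the proofs short. A substantial saving will probably need a better version of Lemma~\ref{lem:swap}.
\item \emph{Dimension 4.} For intrinsic dimensions $(4,4,4)$, the algorithm of Section~\ref{sec:highlow} would need a far larger reduction in rank than Theorem~\ref{thm:rigid} provides. The special case of translates in $\R^4$ is also open.
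\item \emph{Dimension 2.} Theorem~\ref{thm:rigid} requires $a\le1/3$. For $a=1/2$, the grid in its proof is too coarse for the near-diagonal blocks to be negligible. We do not know whether Corollary~\ref{cor:rigid} holds for points and halfplanes.
\item \emph{Pairs.} Corollary~\ref{cor:rigid} improves on geometric partitions in rank, but it does not speed up a single matrix-vector product. In particular, it gives nothing new for Hopcroft's problem.
\end{itemize}

\appendix

\section{Appendix}

\subsection{One partitioning step}\label{app:step}

A \emph{cell} of a nonzero polynomial $g$ on $\R^d$ is a connected component of $\{g\ne0\}$. We use two known results. In both, $D$ is a constant, and the constants in the combinatorial bounds do not depend on~$D$.

\begin{fact}[Guth~\cite{Guth15}; Agarwal, Aronov, Ezra, and Zahl~\cite{AAEZ21}]\label{fact:guth}
Given $N$ semialgebraic sets in $\R^d$, each of constant description complexity and of dimension at most $d'$, we can compute in $O(N)$ expected time a nonzero polynomial of degree at most $D$, each of whose cells meets $O(N/D^{d-d'})$ of the sets.
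\end{fact}

\begin{fact}[see~\cite{ST12,BB12}]\label{fact:cells}
A nonzero polynomial of degree at most $D$ on $\R^d$ has $O(D^d)$ cells. The zero set of a nonzero polynomial of fixed degree meets $O(D^{d-1})$ of them.
\end{fact}

Consider a range matrix with row set $X_0$ and intrinsic dimension $d\le1/a$. By listing every set of $d$ coordinates sufficiently often and adding dummy inequalities, we may assume the following form, for a constant $\ell$. Each row $x$ has points $p_1(x),\ldots,p_\ell(x)\in\R^d$. Each column $y$ has polynomials $f_{y,1},\ldots,f_{y,\ell}$ of constant degree. The entry $(x,y)$ is determined by $y$ and the outcomes of the $\ell$ \emph{tests} $f_{y,j}(p_j(x))>0$.

We perturb the input so that few points can lie on a partitioning surface. Fix $D$ and let $w=3D+1$. For the $i$-th row $x$, and for all $y$ and $j$, replace
\[ p_j(x)\ \text{ by }\ p_j(x)+\vartheta^2\,(i,i^w,\ldots,i^{w^{d-1}}),\qquad\text{and}\qquad f_{y,j}\ \text{ by }\ f_{y,j}-\vartheta. \]
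For all sufficiently small $\vartheta>0$, no test changes its outcome, and no $f_{y,j}$ is identically zero. Moreover, for each $j$, a nonzero polynomial of degree at most $3D$ vanishes on fewer than $\binom{3D+d}{d}$ of the points $p_j(x)$.

To see the last claim, take $\binom{3D+d}{d}$ rows and evaluate all monomials of degree at most $3D$ at their points. The determinant of the resulting square matrix is a polynomial in $\vartheta$. Its leading coefficient is a generalized Vandermonde determinant with distinct positive nodes $i$ and distinct exponents, and so is nonzero.

We treat $\vartheta$ symbolically. The algorithm of Fact~\ref{fact:guth} derives its polynomial from a sample of constant size and then checks it against the input sets one at a time. So each decision below is a first-order statement of constant size about $\vartheta$ and $O(1)$ input numbers. Quantifier elimination~\cite{BPR06} evaluates it, for all sufficiently small $\vartheta$, in constant time.

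\begin{lemma}\label{lem:step}
There is a constant $\kappa\ge1$, independent of $D$, for which the following holds with $h=D^d$. Given a set $X'$ of rows, a set $Y'$ of columns, an index $j\le\ell$, and a nonzero polynomial $g_0$ of degree at most $D$, we can partition $X'$ into at most $\kappa h$ parts $\tau$, and compute a \emph{crossing set} $Y'_\tau\subseteq Y'$ for each, in $O(|X'|+|Y'|)$ expected time, so that:
\begin{enumerate}
\item[(a)] $|\tau|\le\max\{1,\kappa|X'|/h\}$ and $|Y'_\tau|\le\kappa|Y'|/h^a$;
\item[(b)] each column lies in at most $\kappa h^{1-a}$ crossing sets;
\item[(c)] if $y\in Y'\setminus Y'_\tau$, then the $j$-th test of $y$ has the same outcome for all $x\in\tau$;
\item[(d)] either $\tau$ is a singleton, or the points $p_j(x)$ with $x\in\tau$ lie in one cell of $g_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Fact~\ref{fact:guth}, compute $g_1$ for the points $p_j(x)$ with $x\in X'$, and $g_2$ for the zero sets of the polynomials $f_{y,j}$ with $y\in Y'$. Let $g=g_0g_1g_2$, which has degree at most $3D$.

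Each nonempty cell of $g$ gives a part, whose crossing set consists of the columns whose zero sets meet the cell. Each of the $O(D^d)$ points on the zero set of $g$ gives a singleton part with an empty crossing set.

A cell of $g$ lies inside a cell of each factor. This gives (a) and (d), as $D\ge h^a$. Fact~\ref{fact:cells} gives (b) and the number of parts, as $D^{d-1}\le h^{1-a}$. Property (c) holds because cells are connected.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:cover}}\label{app:cover}

Given $\eps>0$, choose $D$ so large that $\kappa\le h^\eps$. Let $i^*=\lfloor\log_hP\rfloor$, so that $\kappa^{i^*}=\OOO(1)$. If no set $X_0$ is specified, take $X_0=X$.

We will build a tree whose nodes are rectangles. A node has a \emph{level} $j\in\{1,\ldots,\ell+1\}$, with the invariant that for each of its columns, tests $1,\ldots,j-1$ have constant outcomes over its rows. The \emph{name} of a node is the sequence of levels on the path from the root to the node. It starts at 1, is nondecreasing, and has length at most $i^*+1$. So there are only $\log^{O(1)}n$ possible names.

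\paragraph{Preprocessing.}
For each name $\nu$ we define a partition $\mathcal G_\nu$ of $X_0$. The name $(1)$ gets the trivial partition. Suppose that $\nu$ ends in $j\le\ell$ and has length at most $i^*$. For each part $\Gamma\in\mathcal G_\nu$, use Fact~\ref{fact:guth} to compute a polynomial $g_{\nu,\Gamma}$ of degree at most $D$ for the points $p_j(x)$ with $x\in\Gamma$. Split $\Gamma$ according to the cells of this polynomial, making a singleton of each point on its zero set. The resulting partition of $X_0$ is assigned to both extensions $(\nu,j)$ and $(\nu,j+1)$.

After increasing $\kappa$ if necessary, a name of length $i+1$ has parts of size at most $\max\{1,s_0(\kappa/h)^i\}=\OOO(s_0/h^i)$. The total time is $\OOO(s_0)$.

\paragraph{The tree.}
The root is $X\times Y$, at level~1. We maintain that the row set of a node named $\nu$ lies inside one part of $\mathcal G_\nu$. Consider a node $X'\times Y'$ with name $\nu$, level $j$, and depth $i$.
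\begin{itemize}
\item If $j=\ell+1$, every column is constant on $X'$. Delete the zero columns and output the node as a full rectangle of scale $h^i$.
\item If $j\le\ell$ and $i=i^*$, output the node as an open rectangle of scale $P$. Note that $P/h<h^{i^*}\le P$.
\item Otherwise, let $\Gamma$ be the part of $\mathcal G_\nu$ that contains $X'$, and apply Lemma~\ref{lem:step} with $g_0=g_{\nu,\Gamma}$. Each part $\tau$ gives two children: $\tau\times Y'_\tau$ at level $j$, and $\tau\times(Y'\setminus Y'_\tau)$ at level $j+1$. Properties (c) and (d) preserve the two invariants. Empty children are dropped.
\end{itemize}
The children of a node partition it, so the output is a partial cover. A class consists of the output rectangles with a given name. The second invariant is the required alignment.

\paragraph{Analysis.}
Fix a name of length $i+1$. Each part $\tau$ produces at most one child of a given name. By induction, the nodes with this name have disjoint row sets, there are at most $(\kappa h)^i$ of them, and each has at most $\max\{1,s(\kappa/h)^i\}$ rows.

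A step that keeps the level multiplies the number of columns of a node by at most $\kappa/h^a$. It multiplies the number of nodes containing a given column by at most $\kappa h^{1-a}$. For a step that raises the level, the corresponding factors are $1$ and $\kappa h$, which exceed the former by at most a factor $h$. There are at most $\ell$ such steps. So a node has at most $h^\ell t(\kappa/h^a)^i$ columns, and a column lies in at most $h^\ell(\kappa h^{1-a})^i$ nodes of this name. Since $h^\ell$ is a constant and $\kappa^i=\OOO(1)$, properties (i)--(iii) follow.

The expected time at a node is linear in its number of rows and columns. Summing over the nodes of each name, and then over the names, gives $\OOO(s+tP^{1-a})$.
\hfill\qed

{\small
\begin{thebibliography}{99}

\bibitem{AASW26}
A.~Abboud, S.~Akmal, R.~Safier, and N.~Wallheimer.
Lower bounds for structured OMv, APSP, and triangle detection.
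arXiv:2611.39095, 2026.

\bibitem{AAEKS22}
P.~K. Agarwal, B.~Aronov, E.~Ezra, M.~J. Katz, and M.~Sharir.
Intersection queries for flat semi-algebraic objects in three dimensions and related problems.
In \emph{Proc.\ 38th SoCG}, 2022.

\bibitem{AAEZ21}
P.~K. Agarwal, B.~Aronov, E.~Ezra, and J.~Zahl.
Efficient algorithm for generalized polynomial partitioning and its applications.
\emph{SIAM J. Comput.}, 50(2):760--787, 2021.

\bibitem{AMS13}
P.~K. Agarwal, J.~Matou\v{s}ek, and M.~Sharir.
On range searching with semialgebraic sets II.
\emph{SIAM J. Comput.}, 42(6):2039--2062, 2013.

\bibitem{AS02}
P.~K. Agarwal and M.~Sharir.
The number of congruent simplices in a point set.
\emph{Discrete Comput. Geom.}, 28(2):123--150, 2002.

\bibitem{ALPPW26}
J.~Alman, B.~Li, N.~Pant, K.~Pratt, and R.~Williams.
Finding hypercliques faster than brute force.
arXiv:2611.05082, 2026.

\bibitem{AV26}
J.~Alman and V.~Vassilevska Williams.
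Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs.
arXiv:2610.06783, 2026.

\bibitem{AW17}
J.~Alman and R.~Williams.
Probabilistic rank and matrix rigidity.
In \emph{Proc.\ 49th STOC}, 2017.

\bibitem{AMiS20}
B.~Aronov, E.~Y. Miller, and M.~Sharir.
Eliminating depth cycles among triangles in three dimensions.
\emph{Discrete Comput. Geom.}, 64, 2020. arXiv:1607.06136.

\bibitem{ArS18}
B.~Aronov and M.~Sharir.
Almost tight bounds for eliminating depth cycles in three dimensions.
\emph{Discrete Comput. Geom.}, 59, 2018. arXiv:1512.00358.

\bibitem{BB12}
S.~Barone and S.~Basu.
Refined bounds on the number of connected components of sign conditions on a variety.
\emph{Discrete Comput. Geom.}, 47(3):577--597, 2012.

\bibitem{BPR06}
S.~Basu, R.~Pollack, and M.-F. Roy.
\emph{Algorithms in Real Algebraic Geometry}.
Springer, 2nd edition, 2006.

\bibitem{BOS94}
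M.~de~Berg, M.~Overmars, and O.~Schwarzkopf.
Computing and verifying depth orders.
\emph{SIAM J. Comput.}, 23(2):437--446, 1994.

\bibitem{Chan23}
T.~M. Chan.
Finding triangles and other small subgraphs in geometric intersection graphs.
In \emph{Proc.\ 34th SODA}, 2023. arXiv:2211.05345.

\bibitem{CIMY26}
T.~M. Chan, R.~Itakura, Z.~Ma, and Y.~Yu.
The 3-uniform hyperclique hypothesis is false.
arXiv:2611.06813, 2026.

\bibitem{CY26}
T.~M. Chan and Y.~Yu.
Computing the girth of a segment intersection graph.
arXiv:2603.21585, 2026.

\bibitem{CEG92}
B.~Chazelle, H.~Edelsbrunner, L.~J. Guibas, R.~Pollack, R.~Seidel, M.~Sharir, and J.~Snoeyink.
Counting and cutting cycles of lines and rods in space.
\emph{Comput. Geom.}, 1(6):305--323, 1992.

\bibitem{Claude26}
Claude (Anthropic).
A $2^{o(n)}$ time algorithm for 3-SAT.
Manuscript, October 2026.

\bibitem{DLSW26}
M.~L. Do\u{g}an, V.~Lysikov, K.~Sakabe, and M.~Walter.
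Tensor value and the 9/4 bound for matrix multiplication.
arXiv:2611.09716, 2026.

\bibitem{Fischer26}
N.~Fischer.
The hyperclique hypothesis is false.
arXiv:2611.03880, 2026.

\bibitem{Guth15}
L.~Guth.
Polynomial partitioning for a set of varieties.
\emph{Math. Proc. Cambridge Philos. Soc.}, 159(3):459--469, 2015.

\bibitem{KKMRSS19}
H.~Kaplan, K.~Klost, W.~Mulzer, L.~Roditty, P.~Seiferth, and M.~Sharir.
Triangles and girth in disk graphs and transmission graphs.
In \emph{Proc.\ 27th ESA}, 2019.

\bibitem{LR83}
G.~Lotti and F.~Romani.
On the asymptotic complexity of rectangular matrix multiplication.
\emph{Theoret. Comput. Sci.}, 23(2):171--185, 1983.

\bibitem{ST12}
J.~Solymosi and T.~Tao.
An incidence theorem in higher dimensions.
\emph{Discrete Comput. Geom.}, 48(2):255--280, 2012.

\bibitem{Valiant77}
L.~G. Valiant.
Graph-theoretic arguments in low-level complexity.
In \emph{Proc.\ 6th MFCS}, 1977.

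\end{thebibliography}
}

\end{document}
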